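\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\QED}{\hfill$\blacksquare$\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof:}\ }

\title{Ex Post Equilibrium with Non-Bossy Winners\\ in Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\bf Abstract:}

This paper studies the tradeoff between communication and social surplus in
deterministic combinatorial auctions that are played in ex post equilibrium.
The best known auctions of this kind are based on the VCG mechanism, and it has
been conjectured that nothing better exists. We prove the conjecture, up to a
constant factor for general valuations and a factor of $O(\sqrt{\log m})$ for
submodular valuations, for all auctions with {\em non-bossy winners}. In such an
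auction, a buyer who receives some goods cannot change the bundles of the others
without changing his own. The influence of losing bids, the payments and the form
of the protocol are unrestricted. With $n$ buyers, $m$ goods and $2^k$ bits of
communication, $k\ge\log m$, such an auction loses a factor of
$\Omega(\min\{n,m/k\})$ of the surplus for general valuations, and a factor of
$\Omega(\min\{n,\sqrt{m/(k\log m)}\})$ for submodular valuations. The proof does
not characterize the auctions. It shows that the contest for one very valuable
good prevents a buyer from harming another buyer at a negligible cost to himself.

\section{Introduction}

Holzman, Kfir-Dahav, Monderer and Tennenholtz \cite{HKMT} observed that ex post
equilibria of a combinatorial auction may differ greatly in the amount of
communication they require, and they asked how much surplus must be given up in
order to communicate less. They studied this question for the bundling equilibria
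of the Vickrey-Clarke (VC) auction, in which the buyers bid only on a fixed family
of bundles.\footnote{With at least three buyers, these are essentially all the
equilibria that are common to all VCG auctions \cite{HM}.} When the seller may
also design the auction, their question becomes a central problem of algorithmic
mechanism design: what fraction of the optimal surplus can a deterministic
protocol guarantee in ex post equilibrium, if it may use only $2^k$ bits?

The best known protocols are {\em maximal in range}. They maximize the surplus
over a fixed set of allocations and charge VCG payments \cite{NR}. With $m$ goods
they lose a factor of $O(m/k)$ for general valuations, and $O(\sqrt{m/k})$ for
submodular or subadditive valuations \cite{QW}. These losses are large. With
polynomial communication, protocols that ignore incentives lose only $O(\sqrt m)$
for general valuations and a constant for submodular ones (see, e.g.,
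\cite{NS,LLN}). Randomized truthful protocols lose $O(\sqrt m)$ and
$O((\log\log m)^2)$, respectively \cite{DNS,AKS}. Nevertheless, it has been
conjectured that maximal in range protocols are optimal among the deterministic
ones (see the discussions in \cite{QW,RTWZ}).

Polynomial lower bounds in support of this conjecture are known in three
restricted settings. The first is that of maximal in range protocols themselves,
and more generally of affine maximizers \cite{DN,DSS,QW}. The second allows only
value queries \cite{Dob}. The third replaces ex post equilibrium by dominant
strategies in the extensive form of the protocol \cite{DRV,Qiu}.\footnote{In the
third setting the bound is tight for general valuations, and it is
$\Omega((m/k)^{1/5})$ for XOS valuations \cite{Qiu}. That setting constrains the
protocol, whereas we constrain the allocation function, so the results are
incomparable.} For arbitrary ex post equilibria, only constant-factor separations
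are known \cite{AKSW,RTWZ}.

One way to go beyond the first setting is to show, in the manner of Roberts
\cite{Roberts}, that reasonable truthful auctions must be affine maximizers. Lavi,
Mu'alem and Nisan \cite{LMN} obtained a theorem of this kind for general
valuations, assuming independence of irrelevant alternatives and some further
conditions. For valuations without complements, there is such a theorem for two
subadditive buyers when all goods must be allocated \cite{DS}.\footnote{See also
\cite{Vidali}, where more buyers are treated under a stability condition, and
\cite{NathSen}, where non-bossiness yields affine maximizers in sufficiently rich
domains.} We know of no such theorem for many submodular buyers when goods may
remain unsold.

In this paper we obtain the lower bounds without a characterization. Our only
structural assumption is that {\bf winners are not bossy}: if a buyer receives the
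same non empty bundle under two of his reports, then the whole allocation is the
same under both. This weakens the non-bossiness condition of Satterthwaite and
Sonnenschein \cite{SS}, which in turn follows from independence of irrelevant
alternatives.\footnote{That axiom says that the outcome can change from $\gamma$
to $\gamma'$ only if some buyer changes the difference between his values for
$\gamma$ and $\gamma'$. If a single buyer changes his report, and he has the same
bundle in both allocations, no such difference changes. Unlike the notion studied
in \cite{PSZ}, our condition does not involve the payments.} The condition holds
for bundling equilibria and for affine maximizers, when ties are broken by a fixed
order. It does not restrict losers at all. In particular, it allows the bids of
buyers who receive nothing to determine prices, weights or the range of the
auction.

We prove that under this assumption, $n$ buyers and $2^k$ bits entail a loss of
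$$\Omega\Big(\min\Big\{n,\frac mk\Big\}\Big)\quad\mbox{for general valuations},$$
$$\Omega\Big(\min\Big\{n,\sqrt{\frac{m}{k\log m}}\Big\}\Big)\quad\mbox{for
submodular valuations}.$$
The first bound is optimal up to a constant, and the second up to a factor of
$O(\sqrt{\log m})$. To our knowledge, the second is the first polynomial lower
bound on ex post equilibria with submodular buyers and unrestricted communication
that applies beyond affine maximizers. Both bounds hold even if all values are
integers of polynomial size. We do not settle the conjecture for auctions with
bossy winners.

The new ingredient is a {\em saturation theorem}. Roughly, it says that if the
auction is able to give every buyer in some group a best possible bundle, then it
does so whenever the stakes are high enough. For a maximal in range auction this
is immediate. For other auctions it requires proof, because a buyer who is
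indifferent between two bundles could take the one that ruins another buyer. We
exclude this by making one good so valuable that it must go to one of these two
buyers, and by measuring the utility of the second buyer through the bid at which
he would take that good.\footnote{A very valuable good is also used, for a
different purpose, in \cite{Qiu}.} Given the saturation theorem, we follow the
approach that was developed for maximal in range auctions \cite{BDF,DSS,QW}: we
show that the range is large, find a shattered set of goods, and embed the set
disjointness problem.

Section 2 defines ex post equilibrium in protocols, and Section 3 describes the
auctions. Section 4 introduces non-bossy winners and proves the saturation
theorem. Section 5 derives the tradeoff between surplus and communication.

\section{Ex post equilibrium in communication protocols}

Let $N=\{1,\ldots,n\}$ be a set of agents, each of whom knows his own type. In a
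{\bf protocol}, the agents write bits on a public board. The bits written so far
determine who writes next, and the final content of the board determines the
outcome, including the payments. The length of the protocol is the largest number
of bits that may be written.

A {\bf strategy} tells an agent what to write, as a function of his type and of
the board. A profile of strategies is an {\bf ex post equilibrium} if, whatever the
types are, no agent gains by deviating while the others follow their strategies.

A protocol and an ex post equilibrium together define a function from profiles of
types to outcomes, that is, a {\bf direct mechanism}. One possible deviation is to
behave as another type would, so in this direct mechanism no agent gains by
misreporting his type. Such a mechanism is called {\bf truthful}. We will bound
from below the length of every protocol that computes the allocation of a truthful
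mechanism. The bounds therefore apply to all ex post equilibria that induce this
mechanism, however interactive they are.

\section{Combinatorial auctions}

A seller offers a set $A$ of $m$ goods to the buyers in $N$. An {\bf allocation}
$\gamma$ gives the buyers pairwise disjoint bundles $\gamma_i\subseteq A$, and the
seller keeps the remaining goods. A {\bf valuation} is a function $v_i$ on $2^A$
with $v_i(\emptyset)=0$. Its {\bf marginals} are the numbers
$v_i(T\cup\{a\})-v_i(T)$, for $a\notin T$. We assume:

$\bullet$ {\bf Free disposal}: All marginals are non negative.

$\bullet$ {\bf Quasi linear utilities}: A buyer who receives $T$ and pays $p$ has
utility $v_i(T)-p$.

$\bullet$ {\bf Integer values}: Valuations take integer values.\footnote{This only
strengthens the lower bounds, because the properties of mechanisms defined below
are preserved when the domain is restricted. For the same reason, a lower bound for
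submodular valuations applies to XOS and subadditive valuations.}

A valuation is {\bf submodular} if the marginal of each good is non increasing in
$T$. Let $V^{gen}$ be the set of all valuations and $V^{sub}$ the set of submodular
ones. The letter $V$ stands for either set. Both are closed under sums. Both are
also closed under adding an additive function with integer coefficients, provided
that the marginals stay non negative. We use two additive functions: for a good
$y$ and a bundle $B$,
$$\chi_y(T)=|T\cap\{y\}|,\qquad \sigma_B(T)=|T\cap B|-|T\setminus B|.$$
Note that $B$ is the unique maximizer of $\sigma_B$. Two functions on $2^A$ are
{\bf within $\eta$} of each other if they differ by at most $\eta$ on every bundle.

A direct mechanism on $V$ is a pair $(d,c)$. At the profile $v\in V^n$, buyer $i$
receives $d_i(v)$ and pays $c_i(v)$. Truthfulness has two standard consequences,
for fixed reports of the buyers other than $i$. First, the payment of $i$ depends
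only on his bundle. Thus every bundle $T$ that he can attain has a {\bf price}
$p(T)$, and he receives an attainable bundle that maximizes $v_i(T)-p(T)$. Second,
if he receives $T$ when reporting $u$ and $T'$ when reporting $u'$, then
$$(u-u')(T)\ge (u-u')(T').\eqno{(3.1)}$$
This is known as weak monotonicity.

The {\bf surplus} of $\gamma$ is $S(v,\gamma)=\sum_{i\in N}v_i(\gamma_i)$, and
$S_{max}(v)$ is its maximum over all allocations. For a positive integer $\alpha$,
we say that the mechanism has {\bf ratio} $\alpha$ if
$$S(v,d(v))\ge S_{max}(v)/\alpha\quad\mbox{for every $v\in V^n$.}\eqno{(3.2)}$$
The {\bf communication complexity} of the mechanism is the least length of a
protocol that determines $d(v)$ for all profiles whose values are at most $m^9$.
We do not require individual rationality, or that the protocol compute the
payments. Logarithms are to base 2.

\section{Non-bossy winners}

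A mechanism has {\bf non-bossy winners} if for every profile $v$, buyer $i$ and
report $v_i'$,
$$d_i(v_i',v_{-i})=d_i(v)\ne\emptyset\quad\mbox{implies}\quad
d(v_i',v_{-i})=d(v).\eqno{(4.1)}$$

Suppose, for instance, that $d(v)$ maximizes an expression of the form
$\psi_0(\gamma)+\sum_i\psi_i(v_i,\gamma_i)$ over a fixed set of allocations, with
ties broken by a fixed order. Given the bundle of $i$, the chosen allocation is the
first one that maximizes the remaining terms, and these do not involve $v_i$. Hence
(4.1) holds. This covers affine maximizers and bundling equilibria, as well as
non linear rules such as selling $A$ to the buyer who maximizes
$\lfloor\log(1+v_i(A))\rfloor$.

We use (4.1) only through the following consequence, which is a form of the strong
monotonicity of \cite{LMN}.

\begin{proposition}
Let $(d,c)$ be truthful with non-bossy winners, and let $d_i(v)=B\ne\emptyset$. If
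$v_i'\in V$ and $B$ is the unique maximizer of $v_i'-v_i$, then
$d(v_i',v_{-i})=d(v)$.
\end{proposition}

\pf By (3.1), buyer $i$ still receives $B$. Now apply (4.1).\QED

The next example shows that truthfulness and (4.1) are compatible with a very large
range and very little communication.

\medskip
\noindent{\bf Example 1}

There are two buyers, $m$ is even, and nobody pays. Buyer 1 receives the bundle of
$m/2$ goods that he values most, with ties broken by a fixed order, and buyer 2
receives the other goods. This mechanism is truthful, satisfies (4.1), and needs
only $m$ bits. Its range contains every partition of $A$ into two halves, and
maximizing the surplus over that range requires exponential communication. The
mechanism avoids this cost by letting buyer 1 ignore the harm he does to buyer 2.
However, it has no finite ratio, since buyer 2 cannot obtain a good that buyer 1
takes, however much he values it.

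\medskip
We now show that a finite ratio rules out such behavior, even if the ratio is
very large.

\subsection{The saturation theorem}

A bundle $T$ {\bf saturates} a valuation $g$ if $g(T)=g(A)$.

\begin{theorem}
Let $(d,c)$ be a truthful mechanism on $V$ with ratio $\alpha$ and non-bossy
winners. Let $K\subseteq N$, let $v^0\in V^n$, and let $\varepsilon\ge m$ be an
integer. Suppose that for every $i\in K$ there are $g_i\in V$ and $y_i\in A$ such
that:
\begin{itemize}
\item All marginals of $v_i^0$ are at least 2, and $v_i^0(A)\le\varepsilon$.
\item Every bundle that saturates $g_i$ contains $y_i$.
\item The bundle $d_i(v^0)$ saturates $g_i$.
\end{itemize}
Define the profile $v^*$ by $v_i^*=v_i^0$ for $i\notin K$, and
$$v_i^*(T)=105\,\alpha\varepsilon|K|\cdot g_i(T)+|T|\quad\mbox{for $i\in K$.}
\eqno{(4.2)}$$
Then $d_i(v^*)$ saturates $g_i$ for every $i\in K$.
\end{theorem}

The point is that the reports (4.2) do not depend on the valuations $v_i^0$,
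$i\in K$, or on the allocation $d(v^0)$. A saturating allocation is known to exist
in the range, and the mechanism has to find one without any hint. We call $y_i$
the {\bf key} of buyer $i$. The proof is given in Subsection 4.3.

\subsection{The contest for a single good}

In this subsection we fix two buyers $i\ne j$, a good $y$, and the reports of all
other buyers. We write $(u,w)$ for the profile in which $i$ reports $u$ and $j$
reports $w$.

Inequality (3.1) compares two reports of $i$ against the same report of $j$. The
next proposition says that when $j$ values $y$ very highly, (3.1) approximately
survives a small change in the report of $j$. It does not assume (4.1).

\begin{proposition}
Let $(d,c)$ be a truthful mechanism on $V$ with ratio $\alpha$. Let $u,u',w\in V$,
and let $\eta$ be a positive integer. There is an integer $\theta\ge0$ with the
following property. If $w_1,w_2\in V$ are within $\eta$ of $w+\theta\chi_y$, and
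buyer $i$ receives $T$ at $(u,w_1)$ and $T'$ at $(u',w_2)$, then
$$(u-u')(T)\ge(u-u')(T')-52\,\alpha\eta.$$
\end{proposition}

\pf Let $W$ be the least multiple of $10\eta$ such that
$$W\ge\max\{u(A),u'(A)\}+w(A)+\eta+\sum_{l\ne i,j}v_l(A).$$
We consider only integers $\theta$ with $4\alpha W\le\theta\le8\alpha W$. Call
$\tilde w\in V$ {\bf $\theta$-near} if it is within $\eta$ of $w+\theta\chi_y$.

For $x\in\{u,u'\}$ and an integer $z\ge W$, define
$$x^z(B)=z\quad\mbox{if $y\in B$},\qquad x^z(B)=x(B)\quad\mbox{if $y\notin B$}.$$
Since $z\ge x(A)$, this is a valuation. It is submodular if $x$ is: the marginal
of $y$ at $B$ is $z-x(B)$, and the marginal of any other good equals that of $x$ if
$y\notin B$ and is zero if $y\in B$. Thus $x^z\in V$.

Let $\tilde w$ be $\theta$-near. At $(x^z,\tilde w)$, the surplus of an allocation
is at most $W+z$ if $i$ receives $y$, at most $W+\theta$ if $j$ receives $y$, and at
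most $W$ otherwise. On the other hand, $S_{max}\ge z$, and
$S_{max}\ge\theta-\eta\ge3\alpha W$. By (3.2) we obtain:
\begin{itemize}
\item[(a)] For every $z\ge W$, the good $y$ goes to $i$ or to $j$.
\item[(b)] For $z=W$ it goes to $j$. By the same estimate, it goes to $j$ at the
profile $(x,\tilde w)$.
\item[(c)] For $z=10\alpha^2W$ it goes to $i$.
\end{itemize}
Let $\tau(x,\tilde w)$ be the least integer $z\ge W$ for which $i$ receives $y$ at
$(x^z,\tilde w)$. By (b) and (c),
$$W<\tau(x,\tilde w)\le10\alpha^2W.\eqno{(4.3)}$$
By (3.1), buyer $i$ receives $y$ for every $z\ge\tau(x,\tilde w)$.

\medskip
\noindent{\bf Claim 1:} If $\tilde w$ is $\theta$-near, $\hat w$ is $\theta'$-near
and $\theta'\ge\theta+5\eta$, then $\tau(x,\tilde w)\le\tau(x,\hat w)$.

\noindent{\bf Proof of Claim 1:}
Let $z=\tau(x,\tilde w)-1\ge W$. By (a), buyer $j$ receives $y$ at
$(x^z,\tilde w)$. The function $\hat w-\tilde w$ is at least $3\eta$ on bundles
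that contain $y$, and at most $2\eta$ on the other bundles. Hence, by (3.1) for
buyer $j$, he also receives $y$ at $(x^z,\hat w)$. Therefore
$\tau(x,\hat w)>z$.\QED

\noindent{\bf Claim 2:} Let $\tilde w$ be $\theta$-near, let $(x,x')$ be either
$(u,u')$ or $(u',u)$, and let $B$ be the bundle of $i$ at $(x,\tilde w)$. Then
$$(x-x')(B)\ge\tau(x,\tilde w)-\tau(x',\tilde w)-1.$$

\noindent{\bf Proof of Claim 2:}
Consider the prices $p(\cdot)$ that $i$ faces when $j$ reports $\tilde w$. Let $P$
be the least price of an attainable bundle that contains $y$, and let
$$\zeta(x)=P+\max\{x(C)-p(C): C\mbox{ is attainable and }y\notin C\}.$$
Both are well defined by (b) and (c). With the valuation $x^z$, the best utility
from a bundle containing $y$ is $z-P$, and the best utility from any other bundle
is $\zeta(x)-P$. Taking $z=\tau(x,\tilde w)$ and $z=\tau(x,\tilde w)-1$ gives
$$\tau(x,\tilde w)-1\le\zeta(x)\le\tau(x,\tilde w),$$
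and the same holds for $x'$. By (b), $y\notin B$. Hence $\zeta(x)=P+x(B)-p(B)$,
whereas $\zeta(x')\ge P+x'(B)-p(B)$. Thus $(x-x')(B)\ge\zeta(x)-\zeta(x')$, and the
claim follows.\QED

We now choose $\theta$. Let $L=4\alpha W/(10\eta)$, and for $l=0,\ldots,L$ let
$$\theta_l=4\alpha W+10\eta l,\qquad F_x(l)=\tau(x,w+\theta_l\chi_y).$$
By Claim 1, $F_u$ and $F_{u'}$ are non decreasing. By (4.3), their total increase
is at most $20\alpha^2W$. Hence there is $l<L$ such that
$$\big(F_u(l+1)-F_u(l)\big)+\big(F_{u'}(l+1)-F_{u'}(l)\big)\le
\frac{20\alpha^2W}{L}=50\alpha\eta.$$
Let $\theta=\theta_l+5\eta$, and let $w_1,w_2$ be $\theta$-near. By Claim 1, both
$\tau(x,w_1)$ and $\tau(x,w_2)$ lie between $F_x(l)$ and $F_x(l+1)$. Therefore
$$|\tau(u,w_1)-\tau(u,w_2)|+|\tau(u',w_1)-\tau(u',w_2)|\le50\alpha\eta.
\eqno{(4.4)}$$
Claim 2 gives
$$(u-u')(T)\ge\tau(u,w_1)-\tau(u',w_1)-1,$$
$$(u'-u)(T')\ge\tau(u',w_2)-\tau(u,w_2)-1.$$
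Adding these and using (4.4), we get
$(u-u')(T)-(u-u')(T')\ge-50\alpha\eta-2\ge-52\alpha\eta$.\QED

If winners are not bossy, then buyer $j$ need not actually value $y$ highly. It is
enough that he receives it.

\begin{proposition}
Let $(d,c)$ be a truthful mechanism on $V$ with ratio $\alpha$ and non-bossy
winners. Let $u,u',w,w'\in V$. Suppose that all marginals of $w$ and $w'$ are at
least 1, and that $w,w'$ are within $\varepsilon$ of each other, where
$\varepsilon\ge m$ is an integer. Suppose that $j$ receives $y$ both at $(u,w)$ and
at $(u',w')$, and let $T$ and $T'$ be the respective bundles of $i$. Then
$$(u-u')(T)\ge(u-u')(T')-104\,\alpha\varepsilon.$$
\end{proposition}

\pf Take $\theta$ from Proposition 2 with $\eta=2\varepsilon$. Let $B$ and $B'$ be
the bundles of $j$ at the two profiles, and define
$$w_1=w+\theta\chi_y+\sigma_B,\qquad w_2=w'+\theta\chi_y+\sigma_{B'}.$$
These functions belong to $V$, because the marginals of $w$ and $w'$ are at
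least 1. They are within $\varepsilon+m\le\eta$ of $w+\theta\chi_y$. As $y\in B$,
the unique maximizer of $w_1-w$ is $B$. By Proposition 1, the allocation at
$(u,w_1)$ is the same as at $(u,w)$. Likewise, the allocation at $(u',w_2)$ is the
same as at $(u',w')$. Now apply Proposition 2.\QED

\subsection{Proof of Theorem 1}

Rename the buyers so that $K=\{1,\ldots,\kappa\}$. Let $\gamma=d(v^0)$ and
$\Delta=105\alpha\varepsilon$. The buyers outside $K$ report according to $v^0$
throughout. For $i\in K$ and an integer $\lambda\ge0$, define two reports:
$$\mbox{the {\bf hinted} report}\quad\lambda g_i+v_i^0+\sigma_{\gamma_i},\qquad
\mbox{the {\bf plain} report}\quad\lambda g_i+|\cdot|.$$
We call $\lambda$ the {\bf level} of the report. Both reports belong to $V$, and all
their marginals are at least 1. At the same level, the hinted report exceeds the
plain one by
$$e_i(T)=v_i^0(T)-2|T\setminus\gamma_i|,\qquad\mbox{and}\qquad
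0\le e_i(T)\le\varepsilon.$$
Say that $i\in K$ is {\bf satisfied} if his bundle saturates $g_i$. We remove the
hints one at a time, proving the following for $r=0,\ldots,\kappa$.

\medskip
\noindent$(P_r)$\quad If buyers $1,\ldots,r$ make plain reports, buyers
$r+1,\ldots,\kappa$ make hinted reports, and all levels lie between $r\Delta$ and
$\kappa\Delta$, then every buyer in $K$ is satisfied.

\medskip
\noindent The theorem is $(P_\kappa)$.

To prove $(P_0)$, start at $v^0$ and switch the buyers in $K$ to their hinted
reports, one after the other. The change in the report of $i$ is
$\lambda g_i+\sigma_{\gamma_i}$. Since $\gamma_i$ saturates $g_i$, it is the unique
maximizer of this change, and it is non empty because it contains $y_i$. By
Proposition 1 the allocation remains $\gamma$, so all buyers in $K$ are satisfied.

Assume $(P_r)$ for some $r<\kappa$, and let $j=r+1$. Let $v$ be a profile as in
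$(P_{r+1})$, with levels $\lambda_1,\ldots,\lambda_\kappa$.

We first show that $j$ is satisfied at $v$. Replace his report by the hinted report
of level $\lambda_j-\Delta$. By $(P_r)$, he then receives a saturating bundle. His
report in $v$ exceeds the new one by $\Delta g_j-e_j$. Hence (3.1) gives
$$\Delta g_j(d_j(v))\ge\Delta g_j(A)-\varepsilon.$$
Since $\Delta>\varepsilon$ and $g_j$ takes integer values, $j$ is satisfied at $v$.
In particular he receives $y_j$.

Next, let $i\in K$, $i\ne j$. Obtain $v'$ from $v$ by two changes: buyer $j$ makes
the hinted report of level $\lambda_j$, and buyer $i$ lowers his level to
$\lambda_i-\Delta$, keeping the kind of his report. By $(P_r)$, both $i$ and $j$ are
satisfied at $v'$. Thus $j$ receives $y_j$ both at $v$ and at $v'$. Moreover, $v_j$
and $v_j'$ are within $\varepsilon$ of each other, and $v_i-v_i'=\Delta g_i$.
Proposition 3, applied with $y=y_j$, gives
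$$\Delta g_i(d_i(v))\ge\Delta g_i(A)-104\alpha\varepsilon.$$
Since $\Delta>104\alpha\varepsilon$, buyer $i$ is satisfied at $v$. This proves
$(P_{r+1})$.\QED

\section{Surplus and communication complexity}

\subsection{The tradeoff}

We can now state the main results. In both, $m$ is assumed to be larger than an
absolute constant, and $k$ is a positive integer.

\begin{theorem}
Let $k\ge\log m$. If a truthful mechanism on $V^{gen}$ has non-bossy winners, ratio
$\alpha$ and communication complexity at most $2^k$, then
$$\alpha\ge\min\Big\{n,\ \frac{m}{4k}-1\Big\}.$$
\end{theorem}

\begin{theorem}
If a truthful mechanism on $V^{sub}$ has non-bossy winners, ratio $\alpha$ and
communication complexity at most $2^k$, then
$$\alpha\ge\frac1{30}\min\Big\{n,\ \sqrt{\frac{m}{k\log m}}\Big\}.$$
\end{theorem}

The ratio $n$ is attained by the bundling equilibrium in which the buyers bid only
on $A$ \cite{HKMT}. For $k=\Omega(\log m)$, Qiu and Weinberg \cite{QW} give maximal
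in range mechanisms that ask each buyer for $2^{O(k)}$ values, with ratio $O(m/k)$
for general valuations and $O(\sqrt{m/k})$ for subadditive valuations. With ties
broken by a fixed order, all these mechanisms satisfy (4.1). We therefore have:

\begin{corollary}
Let $n\le m$ and $C\log m\le k\le m$, where $C$ is a sufficiently large constant.
Among truthful mechanisms with non-bossy winners and communication complexity at
most $2^k$, the best ratio is $\Theta(\min\{n,m/k\})$ for general valuations. For
submodular, XOS and subadditive valuations it lies between
$$\Omega\big(\min\{n,\sqrt{m/(k\log m)}\}\big)\quad\mbox{and}\quad
O\big(\min\{n,\sqrt{m/k}\}\big).$$
\end{corollary}

In particular, with polynomial communication and $n=m$ buyers, the best ratio is
$\Theta(m/\log m)$ for general valuations, and it is at least of order
$\sqrt m/\log m$ for submodular valuations.

\subsection{Proofs of Theorems 2 and 3}

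Both proofs use the {\bf disjointness problem}. Alice holds a subset $X$ of a
finite set $\mathcal D$, Bob holds a subset $Y$, and they must decide whether
$X\cap Y=\emptyset$. Every deterministic protocol for this problem has length at
least $|\mathcal D|$ (see \cite{KN}).

The elements of $\mathcal D$ will be $r$-subsets of $[2r]=\{1,\ldots,2r\}$. We
encode a family $X$ of such subsets by a valuation, in a standard way (cf.\
\cite{NS}). Let $q=(q_1,\ldots,q_{2r})$ be a list of distinct goods. For a bundle
$T$ let $I=\{p:q_p\in T\}$, and define
$$h_{q,X}(T)=\left\{\begin{array}{ll}
2|I| & \mbox{if $|I|<r$,}\\
2r-1 & \mbox{if $|I|=r$ and $I\notin X$,}\\
2r & \mbox{if $|I|>r$, or $|I|=r$ and $I\in X$.}
\end{array}\right.$$
The marginal of a listed good is 2 when $|I|<r-1$, is 1 or 2 when $|I|=r-1$, is 0
or 1 when $|I|=r$, and is 0 when $|I|>r$. Hence $h_{q,X}\in V^{sub}$. We also write
$\overline Y=\{[2r]\setminus I:I\in Y\}$. Directly from the definition, we have:

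\medskip
\noindent$(*)$\quad Suppose that $T$ saturates $h_{q,X}$ and $T'$ saturates
$h_{q',\overline Y}$, and that no index $p$ has both $q_p\in T$ and $q_p'\in T'$.
Then $X\cap Y\ne\emptyset$.

\medskip
\noindent Indeed, the two sets of indices are disjoint and each has at least $r$
elements. So they are complementary $r$-subsets, and the first belongs to
$X\cap Y$.

In both proofs we apply Theorem 1 with $\varepsilon=6\alpha m$. We will have
$\alpha\le m$, $|K|\le m$ and $g_i(A)\le m+1$, so the values in (4.2) are $O(m^5)$,
and the protocol applies to $v^*$.

\medskip
\noindent{\bf Proof of Theorem 2:}

Suppose that $\alpha<n$ and $\alpha+1<m/(4k)$. Let $\nu=\alpha+1$ and
$r=\lfloor m/\nu\rfloor-1$, so that $r\ge4k-1$. Buyers $\nu+1,\ldots,n$ will always
report the zero valuation. Fix distinct goods $y_1,\ldots,y_\nu$. From the remaining
goods choose pairwise disjoint bundles $B_1,\ldots,B_\nu$ of size $r$, uniformly at
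random. For $i\le\nu$ define
$$v_i^0(T)=\left\{\begin{array}{ll}
2|T|+4\alpha m & \mbox{if $T\supseteq B_i\cup\{y_i\}$,}\\
2|T| & \mbox{otherwise.}
\end{array}\right.$$
Say that $i$ is {\bf served} if $d_i(v^0)\supseteq B_i\cup\{y_i\}$. By (3.2), the
surplus is at least $4\nu m=4\alpha m+4m$. If at most one buyer were served, it
would be at most $4\alpha m+2m$. Hence at least two buyers are always served, and
some pair $s\ne t$ is served with probability at least $1/\nu^2$.

By averaging, we can fix the bundles $B_i$ for $i\ne s,t$, and the union
$B_s\cup B_t=\{q_1,\ldots,q_{2r}\}$, so that the conditional probability that $s$
and $t$ are served is still at least $1/\nu^2$. This fixes the reports of all
buyers other than $s$ and $t$. Let $\mathcal D$ be the set of all $r$-subsets $I$ of
$[2r]$ such that $s$ and $t$ are served when $B_s=\{q_p:p\in I\}$. Since
$\nu\le m/4\le2^{k-2}$,
$$|\mathcal D|\ge\binom{2r}{r}\frac1{\nu^2}\ge\frac{2^{4k-1}}{2^{2k-4}}>2^k+2.
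\eqno{(5.1)}$$

Given $X,Y\subseteq\mathcal D$, let $K=\{s,t\}$ and
$$g_s=h_{q,X}+\chi_{y_s},\qquad g_t=h_{q,\overline Y}+\chi_{y_t}.$$
Let $v^*$ consist of the reports (4.2) for $s$ and $t$ and the fixed reports of the
others. If $I\in X\cap Y$, then the profile $v^0$ that corresponds to $I$ meets the
conditions of Theorem 1. Hence $d_s(v^*)$ saturates $g_s$ and $d_t(v^*)$ saturates
$g_t$. Conversely, if these two bundles are saturating, then
$X\cap Y\ne\emptyset$ by $(*)$, because the bundles are disjoint.

Now $v_s^*$ depends only on $X$, and $v_t^*$ depends only on $Y$. Alice and Bob can
therefore run the protocol on $v^*$, with Alice acting for $s$ and Bob for everybody
else. With one more bit each, they announce whether the bundles are saturating.
This solves disjointness on $\mathcal D$ with $2^k+2$ bits, contradicting
(5.1).\QED

The valuations $v_i^0$ above are not submodular. For Theorem 3 we start from
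additive valuations instead, and connect $s$ to $t$ through other buyers. We need
a lemma of Natarajan \cite{Nat} (see also \cite[Lemma 29.4]{SB}). Let $\mathcal F$
be a set of functions from a finite set $G$ to a finite set $K$. A set
$E\subseteq G$ is {\bf shattered} if one can specify two distinct elements of $K$
for each member of $E$, so that all $2^{|E|}$ ways of choosing between them occur as
restrictions of functions in $\mathcal F$. The lemma states that if $D$ is the
largest size of a shattered set, then
$$|\mathcal F|\le|G|^D|K|^{2D}.\eqno{(5.2)}$$

\medskip
\noindent{\bf Proof of Theorem 3:}

Suppose that $\alpha<n/30$ and
$$900\,\alpha^2k\log m<m.\eqno{(5.3)}$$
Let $\nu=22\alpha$, so that $\nu\le n$ and $\nu\le m$. Buyers $\nu+1,\ldots,n$ will
always report the zero valuation. Every function $\varphi:A\to[\nu]$ defines a
profile $v^\varphi$ by
$$v_i^\varphi(T)=2|T|+4\alpha\,|T\cap\varphi^{-1}(i)|,\qquad i\in[\nu].$$
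Here $S_{max}\ge4\alpha m$, so the mechanism obtains a surplus of at least $4m$.
The terms $2|T|$ contribute at most $2m$. Hence at least
$b=\lceil m/(2\alpha)\rceil$ goods $a$ are allocated to the buyer $\varphi(a)$.

To each $\varphi$ we attach a {\bf signature}, which consists of:
\begin{itemize}
\item The set $K$ of buyers $i\in[\nu]$ with $d_i(v^\varphi)\ne\emptyset$, and a
choice of a good $y_i\in d_i(v^\varphi)$ for each $i\in K$.
\item A choice of a set $G$ of exactly $b$ goods such that each $a\in G$ is
allocated to $\varphi(a)$. Note that $\varphi(G)\subseteq K$.
\item The sets $\varphi^{-1}(i)$ for $i\in[\nu]\setminus K$.
\end{itemize}
Functions with the same signature give the same reports to all buyers outside $K$.
This is why no assumption on losers is needed.

\medskip
\noindent{\bf Claim 3:} For some signature, the functions with that signature have
at least $2^b$ distinct restrictions to $G$.

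\noindent{\bf Proof of Claim 3:}
Let $R$ be the largest number of distinct restrictions, over all signatures. There
are at most $(m+1)^\nu$ possibilities for the first part of a signature, and
$\binom mb\le(2e\alpha)^b$ for the second. Given these two parts, the restriction
of $\varphi$ to $A\setminus G$ determines the third part, because
$\varphi(G)\subseteq K$. It thus leaves at most $R$ possibilities for $\varphi$.
Counting all functions, we get
$$\nu^m\le(m+1)^\nu(2e\alpha)^b\,\nu^{m-b}R.$$
As $\nu/(2e\alpha)>4$, this gives $R\ge4^b(m+1)^{-\nu}$. Finally, by (5.3),
$\nu\log(m+1)\le44\alpha\log m\le b$.\QED

Fix such a signature, and let $\mathcal F$ be the set of restrictions. By (5.2),
there is a shattered set $E\subseteq G$ with $m^{3|E|}\ge2^b$. Hence, by (5.3),
$$|E|\ge\frac{m}{6\alpha\log m}>150\,\alpha k.\eqno{(5.4)}$$
No key $y_i$ belongs to $E$, since $y_i$ goes to buyer $i$ for every function with
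our signature. Regard each good in $E$ as an edge that joins the two buyers
specified for it. This gives a multigraph without loops on the vertex set $K$.
Every way of giving each edge to one of its ends occurs in $d(v^\varphi)$, for some
$\varphi$ with our signature. Let $r=3k$.

\medskip
\noindent{\bf Claim 4:} Some two buyers $s,t\in K$ are joined by $2r$ edge-disjoint
paths.\footnote{This is a standard argument, going back to Mader \cite{Mader}.}

\noindent{\bf Proof of Claim 4:}
Otherwise, by Menger's theorem, every set of at least two vertices can be split
into two non empty parts with fewer than $2r$ edges between them. After $|K|-1$
successive splits only singletons remain, and every edge has been cut. Thus
$|E|\le2r\nu=132\alpha k$, contradicting (5.4).\QED

Take these paths to be simple, and number them $1,\ldots,2r$. Let $q_p$ be the edge
of path $p$ at $s$, and $q_p'$ its edge at $t$. (They coincide if the path has one
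edge.) Let $\mathcal D$ be the set of all $r$-subsets of $[2r]$. Given
$X,Y\subseteq\mathcal D$, define
$$g_s=h_{q,X}+\chi_{y_s},\qquad g_t=h_{q',\overline Y}+\chi_{y_t},$$
and let $g_i=h_i+\chi_{y_i}$ for every other $i\in K$. Here $h_i(T)$ is the number
of paths through $i$ for which $T$ contains at least one of the two edges of the
path at $i$. It is a sum of submodular functions, so all the $g_i$ belong to
$V^{sub}$. Let $v^*$ consist of the reports (4.2) for the buyers in $K$, and the
reports fixed by the signature for the others.

\medskip
\noindent{\bf Claim 5:} $d_i(v^*)$ saturates $g_i$ for all $i\in K$ if and only if
$X\cap Y\ne\emptyset$.

\noindent{\bf Proof of Claim 5:}
Let $I\in X\cap Y$. On each path $p\in I$, give every edge to its end that is nearer
to $s$ along the path. On each path $p\notin I$, give every edge to its end that is
nearer to $t$. Then every interior vertex of a path gets one of its two edges on
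that path. Buyer $s$ gets $q_p$ exactly for $p\in I$, and buyer $t$ gets $q_p'$
exactly for $p\notin I$. Since $E$ is shattered, this assignment occurs in
$d(v^\varphi)$ for some $\varphi$ with our signature. In that allocation every
$i\in K$ also receives $y_i$, so $d_i(v^\varphi)$ saturates $g_i$. Theorem 1, with
$v^0=v^\varphi$, shows that $d_i(v^*)$ saturates $g_i$ for all $i\in K$.

Conversely, suppose that all these bundles are saturating. A path with $l$ edges has
$l-1$ interior vertices, and each of them receives an edge of the path. At most one
edge of the path is left for $s$ and $t$ together. Hence there is no $p$ for which
$s$ receives $q_p$ and $t$ receives $q_p'$. By $(*)$, $X\cap Y\ne\emptyset$.\QED

Only $v_s^*$ depends on $X$, and only $v_t^*$ depends on $Y$. As in the proof of
Theorem 2, Alice and Bob can solve disjointness on $\mathcal D$ with $2^k+2$ bits.
But $|\mathcal D|=\binom{2r}{r}\ge2^{3k}>2^k+2$, a contradiction.\QED

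\subsection{More on the scope of the bounds}

The bounds do not rely on very large or very precise numbers.

\medskip
\noindent{\bf Remark 1}
In the proofs of Theorems 2 and 3, at most $m$ buyers make non zero reports, and the
hinted and plain reports have values $O(m^5)$. Hence Proposition 2 is applied with
$W=O(m^6)$, and all valuations in its proof have values $O(m^8)$. Both theorems
therefore hold for mechanisms that are defined only on integer valuations bounded
by $m^9$.

\medskip
Nor does it help to use randomness in computing the allocation, as long as the
allocation function itself is deterministic.

\medskip
\noindent{\bf Remark 2}
Disjointness on $\mathcal D$ requires $\Omega(|\mathcal D|)$ bits even for
randomized protocols that err with probability at most $1/3$ \cite{Raz}. With
different constants, Theorems 2 and 3 thus hold for protocols that output $d(v)$
with probability at least $2/3$.

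\medskip
It remains open whether the bounds hold without (4.1). Our final remark describes
what a better mechanism would have to do.

\medskip
\noindent{\bf Remark 3}
Proposition 2 holds for every truthful mechanism with a finite ratio. Condition
(4.1) enters only through Proposition 1, in which a winner changes his report so as
to favor the bundle that he already receives. Consequently, any truthful mechanism
that beats the bound of Theorem 2 or Theorem 3 must have a profile at which a
winner, by bidding more strongly for his own bundle, keeps that bundle and changes
the bundle of another buyer. No use of the losing bids can take the place of this.

\end{document}
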